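\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bounded approximate solutions of ideal MHD and their distance to weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a bounded field that almost solves the 3-dimensional ideal MHD equations has to be close to a weak solution. This is the case if the error is small compared with a negative power of the logarithm of the Lipschitz constant, and it fails without a restriction of this kind. In particular, at any fixed magnetic Prandtl number, a uniformly bounded vanishing viscosity and resistivity sequence generates the same Young measure as a uniformly bounded sequence of ideal solutions. The proof rests on a stability estimate for the equation $\omega\wedge\omega=0$ among closed two-forms.
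\end{abstract}

\maketitle

\section{Introduction}

The equations of magnetohydrodynamics (MHD) govern the velocity $u$, magnetic field $B$ and total pressure $\Pi$ of an incompressible conducting fluid:
\begin{equation}\label{MHD}
\begin{aligned}
&\partial_t u+\nabla\cdot(u\otimes u-B\otimes B)+\nabla\Pi=\nu\Delta u,\\
&\partial_t B+\nabla\times(B\times u)=\eta\Delta B,\\
&\nabla\cdot u=\nabla\cdot B=0.
\end{aligned}
\end{equation}
Here $\nu$ is the viscosity and $\eta$ the resistivity, and \emph{ideal MHD} is the case $\nu=\eta=0$. We work in $\D=\T^3\times\,]0,1[$, where $\T^3=\R^3/\mathbb Z^3$. A weak solution is a solution in the sense of distributions.

In a turbulent plasma, energy is expected to dissipate as $\nu,\eta\to0$, while magnetic helicity is conserved. Helicity is indeed conserved by ideal limits \cite{FL} and by all weak solutions in $L^3$ \cite{KL}. Bounded weak solutions with both features were constructed in \cite{FLS21,FLS24}, and H\"older continuous ones in \cite{EPP,GS}. It is a separate matter whether such solutions describe the limit $\nu,\eta\to0$, since solutions of \eqref{MHD} may oscillate and converge only to a measure-valued solution \cite{DM}. For the incompressible Euler equations, Sz\'ekelyhidi and Wiedemann \cite{SW} proved that every measure-valued solution is generated by weak solutions. For the compressible Euler equations this is false \cite{CFKW}; see also \cite{GW}.

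In this paper we address the following question, which to our knowledge has been open for MHD. \emph{If a uniformly bounded sequence solves ideal MHD up to errors that tend to zero, is it strongly close to a uniformly bounded sequence of weak solutions?}

The difficulty lies in Ohm's law. The electric field $E=B\times u$ of an ideal solution satisfies $B\cdot E=0$, and for bounded fields this identity survives weak convergence \cite{Tar}. It is therefore imposed from the outset in the schemes above: \cite{FLS21,FLS24} perturb fields that already satisfy $B\cdot E=0$, and \cite{EPP,GS} keep the induction equation exact at every step. A resistive solution, however, has $B\cdot E=\eta B\cdot\nabla\times B$. The intermittent scheme of \cite{BBV} does absorb errors in the induction equation, but its solutions are unbounded and need not conserve helicity.

For the ideal limit we obtain a positive answer:

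\begin{thm}\label{thm:limit}
Let $(u_j,B_j)$ be Leray--Hopf solutions of \eqref{MHD}, uniformly bounded in $L^\infty(\D)$, with $\nu_j,\eta_j\to0$. Suppose that $\max\{\nu_j,\eta_j\}\le\min\{\nu_j,\eta_j\}^\gamma$ for some $\gamma>1/2$ and all large $j$. Then there exist weak solutions $(v_j,b_j)$ of ideal MHD, uniformly bounded in $L^\infty(\D)$, such that
\begin{equation}\label{close}
\norm{v_j-u_j}_{L^p(\D)}+\norm{b_j-B_j}_{L^p(\D)}\to0\qquad\text{for every }p<\infty.
\end{equation}
\end{thm}

The assumption on $\nu_j$ and $\eta_j$ covers every fixed magnetic Prandtl number $\nu/\eta$. By \eqref{close} the two sequences generate the same Young measures, and their energies and cross helicities have the same limits as functions of time. Thus every measure-valued solution obtained in this way is generated by bounded weak solutions.

For the general question, call a tuple $(u,B,\Pi,R,F)$, smooth on $\overline\D$ and with $R$ symmetric, an \emph{approximate solution} if $\nabla\cdot u=\nabla\cdot B=0$ and
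\[
\partial_t u+\nabla\cdot(u\otimes u-B\otimes B)+\nabla\Pi=\nabla\cdot R,\qquad
\partial_t B+\nabla\times(B\times u)=\nabla\times F.
\]
It is \emph{bounded by $M$} if $|u|,|B|,|R|,|F|\le M$. We measure its error and its roughness by
\[
\eps=\norm R_{L^1}+\norm F_{L^1},\qquad \Lambda=2+\norm{\nabla_{x,t}(u,B,F)}_{L^\infty}.
\]

\begin{thm}\label{thm:main}\hfill
\begin{enumerate}[\upshape(a)]
\item Suppose that a sequence of approximate solutions is bounded by $M$ and that $\eps_j^{1/10}\log\Lambda_j\to0$. Then there exist uniformly bounded weak solutions $(v_j,b_j)$ of ideal MHD that satisfy \eqref{close}.
\item There exist $M,c>0$ and a sequence of approximate solutions, bounded by $M$, with the following properties. The errors $R_j$ and $F_j$ tend to zero uniformly, $\eps_j^{5}\log\Lambda_j\to0$, and
\[
\norm{v-u_j}_{L^4(\D)}+\norm{b-B_j}_{L^4(\D)}\ge c
\]
for all $j$ and all weak solutions $(v,b)\in L^4(\D)$ of ideal MHD.
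\end{enumerate}
\end{thm}

Hence the answer is negative in general, and the condition in (a) is sharp apart from the value of the exponent. Part (a) applies to any bounded approximation whose error is a positive power of its smallest length scale. Part (b) has no counterpart in hydrodynamics: if $B\cdot F=0$, and in particular if $B=0$, the proof of (a) needs no assumption on $\Lambda$.

Let us be precise about the scope of these results. The $L^\infty$ bound in Theorem \ref{thm:limit} is an assumption. We do not claim that $(v_j,b_j)$ has the same initial data as $(u_j,B_j)$, or that it satisfies an energy inequality. Nor do we decide whether every bounded approximating sequence shares its Young measure with a sequence of weak solutions.

Our main task is to restore $B\cdot E=0$ by a change that is small in $L^1$ and controlled in $L^\infty$ (Theorem \ref{thm:forms}). Corrections of this type are known for linear constraints, such as closedness of a form \cite{Sch}. For the nonlinear constraint we use Clebsch variables with values in $S^3$, which go back to Kuznetsov and Mikhailov \cite{KM} and were used to approximate given fields in \cite{CKPS}. They are built cell by cell, as is common in quantitative topology (see e.g.\ \cite{Man}). Once $B\cdot E=0$ holds, we apply convex integration \cite{DLS} in the form developed for MHD by Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS21}, following M\"uller and \v Sver\'ak \cite{MS}. From \cite{FLS21} we also take the device of perturbing a two-form through its Clebsch variables or by pullback.

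\section{The Faraday two-form}

\subsection{Closed simple forms}
We write $z=(x,t)$, $x_4=t$, and identify a pair $(B,E)$ with
\[
\omega=B_1\,dx_2\wedge dx_3+B_2\,dx_3\wedge dx_1+B_3\,dx_1\wedge dx_2+\sum_{i=1}^3E_i\,dx_i\wedge dt.
\]
Then $d\omega=0$ means that $\nabla\cdot B=0$ and $\partial_tB+\nabla\times E=0$. Identifying four-forms with functions, we have $\omega\wedge\omega=2B\cdot E$. We call $\omega$ \emph{simple} if $\omega\wedge\omega=0$ a.e., and \emph{regular} if it is smooth on an open set of full measure. Closedness is understood in the sense of distributions. It is preserved by bounded a.e.\ convergence, and the pullback of a smooth closed form by a Lipschitz map is closed.

Cubes are closed, with sides parallel to the axes, and $\ell_P$ is the side length of $P$. The letter $C$ denotes absolute constants unless stated otherwise.

\begin{thm}\label{thm:forms}
Let $\omega$ be a smooth closed two-form on $\overline\D$ with $|\omega|\le1$. Set $\eps=\norm{\omega\wedge\omega}_{L^1}$ and $\Lambda=2+\norm{\nabla\omega}_{L^\infty}$. Then there exists a closed, simple, regular two-form $\tilde\omega$ on $\D$ such that
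\[
|\tilde\omega|\le C,\qquad \norm{\tilde\omega-\omega}_{L^1(\D)}\le C\eps^{1/10}\log\Lambda.
\]
\end{thm}

\subsection{The charge of a cube}
We define the \emph{charge} of $\omega$ in a cube $P$ as
\[
q(\omega,P)=\int_P\omega\wedge\omega.
\]
If $\omega=d\alpha$, this equals the helicity $\int_{\partial P}\alpha\wedge d\alpha$ of the boundary trace. It is thus unchanged by exact perturbations supported inside $P$. It can, however, be passed to a neighbour.

\begin{lem}\label{lem:transfer}
Let $P,P'$ be cubes whose intersection $\Gamma$ is a face, of side $\ell$, of the smaller one. Let $N_\Gamma$ be the open ball of radius $\ell/4$ about the centre of $\Gamma$. Suppose that $\omega$ is smooth and closed, $|\omega|\le M$ in $N_\Gamma$, and $|m|\le M^2\ell^4$. Then there is a one-form $\alpha\in C_c^\infty(N_\Gamma)$ with $|d\alpha|\le CM$ such that adding $d\alpha$ to $\omega$ adds $m$ to the charge of $P$ and $-m$ to that of $P'$.
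\end{lem}

\begin{proof}
By scaling, let $\ell=M=1$. Orient $\Gamma$ as a part of $\partial P$. Fix $\alpha_\pm\in C_c^\infty(N_\Gamma)$ with $\int_\Gamma\alpha_\pm\wedge d\alpha_\pm=\pm1$, and take the sign of $m$. By Stokes' theorem, adding $a\,d\alpha_\pm$ changes the charge of $P$ by
\[
2a\int_\Gamma\alpha_\pm\wedge\omega\pm a^2,
\]
and that of $P'$ by the opposite amount. The integral is bounded by $C$, so this expression equals $m$ for some $a\in[0,C]$.
\end{proof}

In a family of dyadic cubes, or of cubes of a common grid, with disjoint interiors, the balls $N_\Gamma$ are pairwise disjoint. Transfers through different faces are therefore independent.

\subsection{Discussion of the proof}
In \textsection\ref{s:fill} we show that charge is the only obstruction to making $\omega$ simple in a cube. The loss in amplitude is an absolute factor, however rough $\omega$ may be. It then remains to neutralise the charges within a set of small volume, which is done in \textsection\ref{s:forms}.

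A tube of radius $\rho$ filled with a bounded form carries a charge of order $\rho^4$, and its volume per unit length is of order $\rho^3$. Collecting the charges is thus a branched transport problem with the critical exponent $3/4$, as for Hopf singularities of Sobolev maps \cite{HR,Bet}. Each dyadic scale has the same cost, which accounts for the factor $\log\Lambda$.

\section{Filling a cube with a simple form}\label{s:fill}

\begin{prop}\label{prop:fill}
There is an absolute constant $C_0$ with the following property. Let $\omega$ be smooth and closed on a cube $Q$, with $|\omega|\le M$ and $q(\omega,Q)=0$. Then there exists a simple, regular form $\tilde\omega$ on $Q$ such that $|\tilde\omega|\le C_0M$ and $(\tilde\omega-\omega)1_Q$ is closed in $\R^4$.
\end{prop}

We obtain the proposition by iterating a lemma which reproduces its hypotheses on half of the volume. By scaling we may take $Q=[0,1]^4$ and $M=1$.

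\begin{lem}\label{lem:step}
There exist finitely many disjoint cubes $Q_i\subset Q$, of total volume at most $1/2$, and a regular form $\omega'$ on $Q$ such that:
\begin{enumerate}[\upshape(i)]
\item $(\omega'-\omega)1_Q$ is closed and $|\omega'|\le C_0$;
\item $\omega'$ is simple outside $\bigcup_iQ_i$;
\item on each $Q_i$ the form $\omega'$ is smooth up to the boundary, $|\omega'|\le1$ and $q(\omega',Q_i)=0$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
By (iii) we can apply Lemma \ref{lem:step} again in each $Q_i$, and so on. All the forms obtained are bounded by $C_0$. After $k$ steps the form is simple, and is never changed again, outside cubes of total volume at most $2^{-k}$. The a.e.\ limit has the required properties.
\end{proof}

In the rest of the section we prove Lemma \ref{lem:step}. We write $\omega=d\alpha$ with $\alpha$ smooth and $|\alpha|\le C$.

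\subsection{Spherical Clebsch variables}
On $S^3\subset\mathbb C^2$ let $\lambda=\operatorname{Im}\langle w,dw\rangle$, where $\langle w,w'\rangle=\bar w\cdot w'$. We orient $S^3$ so that $\int_{S^3}\lambda\wedge d\lambda=4\pi^2$. For a Lipschitz map $\psi$ into $S^3$, the form $\psi^*d\lambda$ is closed, and it is simple because $S^3$ is 3-dimensional. Given $\rho>0$, set
\[
\nabla^\alpha\psi=d\psi-i\rho^{-2}\alpha\,\psi,\qquad d^\perp\psi=d\psi-\psi\langle\psi,d\psi\rangle.
\]
Since $\langle\psi,d\psi\rangle$ is imaginary, $\psi^*d\lambda(X,Y)=2\operatorname{Im}\langle d^\perp\psi(X),d^\perp\psi(Y)\rangle$. Moreover, $d^\perp\psi$ is an orthogonal projection of $\nabla^\alpha\psi$. Hence
\begin{equation}\label{clebsch}
|\rho^2\psi^*\lambda-\alpha|\le\rho^2|\nabla^\alpha\psi|,\qquad
|\psi^*d\lambda|\le C|d^\perp\psi|^2\le C|\nabla^\alpha\psi|^2.
\end{equation}
Note that $|d^\perp\psi|$ does not change when $\psi$ is multiplied by a function of modulus one.

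We will use the following fact. A null-homotopic $L$-Lipschitz map $\partial[0,1]^k\to S^3$ has a $C(k,L)$-Lipschitz extension to $[0,1]^k$. Indeed, by the Arzel\`a--Ascoli theorem every such map is uniformly close to one of finitely many of them, and the two can be joined along short geodesics.

\begin{lem}\label{lem:clebsch}
If $1/\rho$ is an integer, there is a Lipschitz map $\psi\colon\partial Q\to S^3$ of degree zero with $|\nabla^\alpha\psi|\le C/\rho$.
\end{lem}

\begin{proof}
Divide $\partial Q$ into cubical cells of side $\rho$. Since $|d\alpha|\le1$, on each cell $e$ there is a function $g_e$ with $|\alpha-dg_e|\le C\rho$. If we write $\psi=\exp(ig_e/\rho^2)\psi_e$ on $e$, then $|\nabla^\alpha\psi|$ and $|d\psi_e|$ differ by at most $C/\rho$. Choose $\psi$ arbitrarily at the vertices. As $S^3$ is 2-connected, the fact above lets us extend it successively to the cells of dimension $1$, $2$ and $3$ with $|\nabla^\alpha\psi|\le C/\rho$.

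Let $\alpha^\sharp=\rho^2\psi^*\lambda$. By \eqref{clebsch}, $|\alpha^\sharp-\alpha|\le C\rho$ and $|d\alpha^\sharp|\le C$. Stokes' theorem gives
\[
4\pi^2\rho^4\deg\psi=\int_{\partial Q}\alpha^\sharp\wedge d\alpha^\sharp
=q(\omega,Q)+\int_{\partial Q}(\alpha^\sharp-\alpha)\wedge(d\alpha+d\alpha^\sharp).
\]
Since the charge vanishes, $|\deg\psi|\le C\rho^{-3}$.

There are $8\rho^{-3}$ cells of dimension three. In each of them we can make $\psi_e$ constant on the concentric half-cell, by precomposing with a map that collapses it, and then insert there a map of any degree $k$ with $|k|\le C$. This changes $\deg\psi$ by $k$ and retains a bound $|d\psi_e|\le C/\rho$. We can therefore make the degree zero.
\end{proof}

\subsection{Confining the defect to a layer}
Let $\delta\le1/8$ be the reciprocal of an integer, and divide $Q$ into cubes of side $\delta$. Denote by $\mathcal P$ the family of those that meet $\partial Q$, and by $\mathcal L$ their union. The family $\mathcal P$ has at most $8\delta^{-3}$ members.

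\begin{lem}\label{lem:layer}
There is a smooth closed form $\sigma$ on $Q$, equal to $\omega$ near $\partial Q$, such that:
\begin{enumerate}[\upshape(i)]
\item $|\sigma|\le C(\delta)$ on $Q$, and $|\sigma|\le C_1$ on $\mathcal L$, where $C_1$ is absolute;
\item $\sigma$ is simple on $Q\setminus\mathcal L$;
\item $q(\sigma,P)=0$ for all $P\in\mathcal P$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\psi$ from Lemma \ref{lem:clebsch} with $\rho=\delta^4$. Let $h=\dist(\cdot,\partial Q)$, and let $\pi$ be the radial projection onto $\partial Q$ from the centre of $Q$. On $\{h\le2\delta\}$ we extend $\psi$ by parallel transport:
\[
\psi(z)=\exp\big(ig(z)/\rho^2\big)\,\psi(\pi z),\qquad g(z)=\int_{[\pi z,z]}\alpha.
\]
The homotopy formula gives $|\alpha-\pi^*\alpha-dg|\le Ch$. Consequently
\begin{equation}\label{layerbounds}
|\nabla^\alpha\psi|\le C/\rho\ \text{ on }\{h\le2\rho\},\qquad
|d^\perp\psi|\le C/\rho\ \text{ on }\{h\le2\delta\}.
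\end{equation}
As $\psi$ has degree zero and $|\alpha|\le C$, it extends further to a $C(\delta)$-Lipschitz map $Q\to S^3$. The bounds \eqref{layerbounds} are convex conditions on $d\psi$ with continuous coefficients. Thus, after composing $\psi$ with a slight contraction of $Q$, mollifying and normalising, we may assume that $\psi$ is smooth and that the bounds hold on $\{h\le\rho\}$ and on $\mathcal L$, respectively.

Let $\chi$ be smooth, zero near $\partial Q$ and equal to one on $\{h\ge\rho\}$, with $0\le\chi\le1$ and $|d\chi|\le C/\rho$. Set
\[
\sigma_0=d\big(\alpha+\chi\,(\rho^2\psi^*\lambda-\alpha)\big).
\]
By \eqref{clebsch} and \eqref{layerbounds}, $\sigma_0$ satisfies (i). It is simple on $\{h\ge\rho\}$, and so
\[
\sum_{P\in\mathcal P}|q(\sigma_0,P)|\le C\rho=C\delta^4,\qquad
\sum_{P\in\mathcal P}q(\sigma_0,P)=q(\omega,Q)=0.
\]
The graph on $\mathcal P$ whose edges are the common faces is connected. Along a spanning tree, all charges can be cancelled by transferring at most $C\delta^4$ through each face. Lemma \ref{lem:transfer} carries this out with a perturbation bounded by $C$ and supported in the interior of $\mathcal L$.
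\end{proof}

\subsection{The proof of Lemma \ref{lem:step}}
The amplitude in $\mathcal L$ has grown by the factor $C_1$. Since $\mathcal L$ is thin, we can undo this by dilating its cubes.

Fix $\delta$ so small that the interior of $Q$ contains disjoint cubes $Q_P$, $P\in\mathcal P$, of side $C_1^{1/2}\delta$ and total volume at most $1/2$. This is possible because $C_1$ does not depend on $\delta$ and $\#\mathcal P\le8\delta^{-3}$.

Let $P'$ be the cube concentric with $P\in\mathcal P$ and of half its side. Define $\Phi_1\colon Q\to Q$ as the dilation onto $P$ on each $P'$, as the radial projection onto $\partial P$ on each $P\setminus P'$, and as the identity elsewhere. Let $\Phi_2$ be a diffeomorphism of $Q$, equal to the identity near $\partial Q$, which maps each $Q_P$ homothetically onto $P'$. One obtains $\Phi_2$ by shrinking the cubes, translating them one at a time, and expanding them again. The map $\Phi=\Phi_1\circ\Phi_2$ is Lipschitz and piecewise smooth, fixes $\partial Q$, and does not depend on $\omega$.

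Set $\omega'=\Phi^*\sigma$. This form is regular and bounded by an absolute constant $C_0$. Extending $\Phi$ by the identity, and a potential of $\sigma$ smoothly, we see that $(\omega'-\sigma)1_Q$ is closed, which gives (i). At almost every $z\notin\bigcup Q_P$, either $\Phi(z)\notin\mathcal L$ or $\det D\Phi(z)=0$, which gives (ii). On $Q_P$ the map $\Phi$ is a homothety of ratio $C_1^{-1/2}$ onto $P$. Hence $|\omega'|\le1$ there and $q(\omega',Q_P)=q(\sigma,P)=0$. \qed

\section{The proof of Theorem \ref{thm:forms}}\label{s:forms}

\subsection{Correction inside an open set}

\begin{prop}\label{prop:whitney}
Let $U\subsetneq\T^4$ be open and $d_U=\dist(\cdot,\T^4\setminus U)$. Let $\omega$ be smooth and closed on $\T^4$ with $|\omega|\le M$, and suppose that
\begin{equation}\label{dual}
\Big|\int_{\T^4}\varphi\,\omega\wedge\omega\Big|\le M^2\int_{\T^4}d_U|\nabla\varphi|\qquad\text{for all }\varphi\in C^\infty(\T^4).
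\end{equation}
Then there is a closed form $\tilde\omega$ with $|\tilde\omega|\le CM$ which equals $\omega$ outside $U$ and is simple and regular in $U$.
\end{prop}

\begin{proof}
By the Hahn--Banach theorem, $\omega\wedge\omega=\operatorname{div}J$ for a vector field with $|J|\le M^2d_U$. Decompose $U$ into dyadic Whitney cubes. Then $d_U$ is comparable to $\ell_P$ on each cube $P$, and neighbouring cubes have comparable sides.

For cubes $P,P'$ with a 3-dimensional intersection, consider the flux of a mollification of $J$ from $P$ into $P'$. For small mollification parameters it is bounded by $CM^2\ell_P^4$. Passing to the limit along a diagonal sequence, we obtain numbers $m_{PP'}=-m_{P'P}$ with
\[
|m_{PP'}|\le CM^2\ell_P^4,\qquad\sum_{P'}m_{PP'}=q(\omega,P).
\]
Apply Lemma \ref{lem:transfer} on every common face, with $m=-m_{PP'}$. The resulting form is closed, bounded by $CM$ and smooth in $U$, and it has zero charge in every Whitney cube. Now apply Proposition \ref{prop:fill} in each cube.
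\end{proof}

\subsection{Reduction to the torus}
Let $\omega$ be as in Theorem \ref{thm:forms}. We may assume that $\eps$ is positive and small, since otherwise $\tilde\omega=\omega$ or $\tilde\omega=0$ will do. Let $\delta=\eps/\Lambda$, and let $\theta$ be the mollification of $s\mapsto2\dist(s,\mathbb Z)$ by an even kernel supported in $[-\delta,\delta]$. Pull $\omega$ back by $(x,s)\mapsto(x,\theta(s))$. We get a smooth closed form on $\T^4$, again denoted by $\omega$, such that $f=\omega\wedge\omega$ and $\omega$ satisfy
\begin{equation}\label{torus}
|\omega|\le C,\qquad|\nabla\omega|\le C\Lambda/\eps,\qquad\norm f_{L^1}\le2\eps,\qquad\int_{\T^4}f=0.
\end{equation}
Its pullback by $(x,t)\mapsto(x,\delta+(\frac12-2\delta)t)$ differs from the original form by at most $C\delta\Lambda=C\eps$. It therefore suffices to prove the theorem on $\T^4$ under the assumptions \eqref{torus}.

\subsection{The dyadic decomposition}
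Let $\tau$ be a power of $1/2$ with $\eps^{1/9}\le\tau<2\eps^{1/9}$. Choose $n\le C\log(\Lambda/\eps)$ such that $2^{-n}\Lambda/\eps\le\tau^4$.

Among the dyadic cubes of side at least $2^{-n}$, we call \emph{bad} the maximal ones on which the mean of $|f|$ exceeds $\tau^8$. The unit cube is not bad. We call \emph{good} the cubes of side $2^{-n}$ that lie in no bad cube. Let $\mathcal T$ consist of the good cubes, the bad cubes and all their ancestors. Then
\begin{equation}\label{CZ}
\sum_{P\text{ bad}}|P|\le2\eps\tau^{-8}\le2\tau,\qquad\int_P|f|\le16\tau^8|P|\quad\text{for }P\in\mathcal T.
\end{equation}
For $P\in\mathcal T$, let $G_P$ be the union of those dyadic subcubes of side $\tau\ell_P$ which meet $\partial P$. Thus $\tau|P|\le|G_P|\le8\tau|P|$.

A good cube $P$ contains a point where $|f|\le\tau^8$. In a suitable orthonormal basis, $\omega=a\,e^1\wedge e^2+b\,e^3\wedge e^4$ at this point, with $|b|\le|a|$ and $2|ab|\le\tau^8$. By the choice of $n$, there is hence a constant simple form $\omega_P$ with $|\omega-\omega_P|\le C\tau^4$ on $P$. Write $\omega-\omega_P=d\alpha_P$ with $|\alpha_P|\le C\tau^4\ell_P$. Choose a cutoff function $\chi_P$, supported in the interior of $P$ and equal to one on $P\setminus G_P$, with $|d\chi_P|\le C/(\tau\ell_P)$. Set
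\[
\omega'=\omega-\sum_{P\text{ good}}d(\chi_P\alpha_P),\qquad f'=\omega'\wedge\omega'.
\]
Then $|\omega'-\omega|\le C\tau^3$, and $\omega'$ has the same charge $q_P$ as $\omega$ in each $P\in\mathcal T$. In a good cube,
\begin{equation}\label{good}
\omega'=\omega_P\ \text{ on }P\setminus G_P,\qquad|f'|\le C\tau^3\ \text{ on }G_P.
\end{equation}

\subsection{Completion of the proof}
We verify \eqref{dual} for $\omega'$. Let $\varphi\in C^\infty(\T^4)$. Write $\varphi_S$ for its mean on a set $S$, and $m_P=\varphi_{G_P}$. If $S$ is one of the subcubes forming $G_P$, then
\begin{equation}\label{chain}
|\varphi_S-m_P|\le C(\tau\ell_P)^{-3}\int_{G_P}|\nabla\varphi|.
\end{equation}
To see this, join $S$ to any other subcube by a chain of distinct adjacent subcubes, and use the Poincar\'e inequality on each consecutive pair.

Denote the parent of $P$ by $\hat P$. Charges are additive and the total charge is zero, so
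\begin{equation}\label{tree}
\int_{\T^4}\varphi f'=\sum_{P\text{ good or bad}}\int_P(\varphi-m_P)f'+\sum_{P\in\mathcal T,\ \ell_P<1}q_P\,(m_P-m_{\hat P}).
\end{equation}

If $P$ is good, then \eqref{good} gives $\norm{f'}_{L^1(P)}\le C(\tau\ell_P)^4$. By \eqref{chain} and the Poincar\'e inequality on each subcube,
\[
\Big|\int_P(\varphi-m_P)f'\Big|\le C\tau\ell_P\int_{G_P}|\nabla\varphi|.
\]
If $P$ is bad, then $f'=f$ on $P$. Using $|f|\le C$, \eqref{CZ} and $|G_P|\ge\tau|P|$, we get
\[
\Big|\int_P(\varphi-m_P)f'\Big|\le C\int_P|\varphi-\varphi_P|+|q_P||\varphi_P-m_P|\le C\ell_P\int_P|\nabla\varphi|.
\]
Finally, at the common vertex of $P$ and $\hat P$, the corner subcube of $G_P$ lies in the corner subcube of $G_{\hat P}$. Hence \eqref{CZ}, \eqref{chain} and the Poincar\'e inequality yield
\[
|q_P||m_P-m_{\hat P}|\le C\tau\ell_P\int_{G_P\cup G_{\hat P}}|\nabla\varphi|.
\]
Inserting these estimates in \eqref{tree}, we find
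\[
\Big|\int_{\T^4}\varphi f'\Big|\le C\int_{\T^4}w|\nabla\varphi|,\qquad
w=\sum_{P\text{ bad}}\ell_P1_P+\sum_{P\in\mathcal T}\tau\ell_P1_{G_P}.
\]

Let $U$ be the union of the open $\ell_P$-neighbourhoods of the bad cubes and the open $\tau\ell_P$-neighbourhoods of the sets $G_P$, $P\in\mathcal T$. Then $|\partial U|=0$ and
\[
|U|\le C(n+1)\tau\le C\eps^{1/10}\log\Lambda.
\]
If $U=\T^4$, we may take $\tilde\omega=0$. Otherwise, note that almost every point lies in only one cube of each generation. The second sum in $w$ is thus at most twice its largest term, and $w\le3d_U$. So Proposition \ref{prop:whitney} applies to $\omega'$ with $M=C$. By \eqref{good}, the form $\tilde\omega$ that it provides is also simple outside $U$. Moreover $\norm{\tilde\omega-\omega}_{L^1}\le C|U|+C\tau^3$, and Theorem \ref{thm:forms} follows. \qed

\section{The proofs of Theorems \ref{thm:limit} and \ref{thm:main}(a)}

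\subsection{Convex integration}
Consider states $V=(u,S,B,E)$, with $S$ a symmetric matrix, and the linear system
\begin{equation}\label{linear}
\partial_tu+\nabla\cdot S=0,\qquad\partial_tB+\nabla\times E=0,\qquad\nabla\cdot u=\nabla\cdot B=0.
\end{equation}
We write $z^\pm=u\pm B$, $\M=\{V\colon B\cdot E=0\}$ and
\[
G(V)=|S-u\otimes u+B\otimes B|+|E-B\times u|.
\]
For $r,s>0$, let $K_{r,s}$ be the set of states with
\[
|z^+|=r,\quad|z^-|=s,\quad E=B\times u,\quad S=u\otimes u-B\otimes B+pI\ \text{ for some }|p|\le rs.
\]
Let $\U_{r,s}$ be the interior, relative to $\M$, of the lamination convex hull of $K_{r,s}$, as defined in \cite{FLS21}. It lies in the convex hull of $K_{r,s}$. We need two results from that paper.

\begin{prop}[{\cite[Theorem 6.7 and Propositions 6.8, 7.3, 7.4]{FLS21}}]\label{prop:FLS}\hfill
\begin{enumerate}[\upshape(i)]
\item For each $\tau\in\,]0,1[$ there is $\delta=\delta(r,s,\tau)>0$ such that $\U_{r,s}$ contains every $V\in\M$ with $|z^+|\le\tau r$, $|z^-|\le\tau s$ and $G(V)\le\delta$.
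\item Let $\bar V\in\U_{r,s}$, let $Q$ be a cube and let $\delta>0$. There is a smooth solution $W$ of \eqref{linear}, supported in the interior of $Q$, such that $\bar V+W$ takes values in $\U_{r,s}$ and $\int_Q\dist(\bar V+W,K_{r,s})\le\delta|Q|$.
\end{enumerate}
\end{prop}

The map $(u,S,B,E)\mapsto(au,a^2S,aB,a^2E)$ preserves the wave cone of \eqref{linear}, and so takes $\U_{1,1}$ onto $\U_{a,a}$. By (i), every bounded subset of $\M$ therefore lies in $\U_{a,a}$ for some $a$.

Part (ii) concerns constant states. The next lemma allows us to use it for variable ones.

\begin{lem}\label{lem:flat}
Let $\omega$ be smooth, closed and simple near $z_0$, and let $Q_\rho$ be the cube of side $\rho$ centred at $z_0$. For small $\rho$ there is a smooth, closed and simple form $\omega_\rho$ such that $\omega_\rho-\omega$ is supported in the interior of $Q_\rho$, $\omega_\rho=\omega(z_0)$ on $Q_{\rho/2}$, and $\sup|\omega_\rho-\omega|\to0$ as $\rho\to0$.
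\end{lem}

\begin{proof}
Let $\chi$ be a cutoff function in $Q_\rho$, equal to one on $Q_{\rho/2}$, with $|d\chi|\le C/\rho$. If $\omega(z_0)=0$, pull $\omega$ back by $z\mapsto z-\chi(z)(z-z_0)$, whose derivative is bounded by $C$. Otherwise $\omega$ has constant rank two near $z_0$, and Darboux's theorem gives $\omega=d\phi_1\wedge d\phi_2$. Replace $\phi_i$ by $\phi_i-\chi(\phi_i-T_i)$, where $T_i$ is the affine Taylor polynomial of $\phi_i$ at $z_0$.
\end{proof}

\begin{prop}\label{prop:exact}
Let $O$ be the interior of a cube, and let $V_0\colon O\to\U_{r,s}$ be smooth with $(B_0,E_0)$ closed. For every $\kappa>0$ there exists $V$ with values in $K_{r,s}$ a.e.\ such that $(V-V_0)1_O$ solves \eqref{linear} and
\[
\int_O|z^+-z_0^+|^2+|z^--z_0^-|^2\le\int_O\big(r^2+s^2-|z_0^+|^2-|z_0^-|^2+\kappa\big).
\]
\end{prop}

\begin{proof}
We construct smooth maps $V_k\colon O\to\U_{r,s}$ inductively. Given $V_k$, $\delta>0$ and $z_0\in O$, choose $W$ on the unit cube by Proposition \ref{prop:FLS}(ii) with $\bar V=V_k(z_0)$. Modify $V_k$ in $Q_\rho$ by first applying Lemma \ref{lem:flat} to $(B_k,E_k)$ and then adding the copy of $W$ rescaled to $Q_{\rho/2}$.

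The new values lie in $\M$. As $\rho\to0$ they approach the range of $\bar V+W$, which is a compact subset of $\U_{r,s}$. For small $\rho$ they thus lie in $\U_{r,s}$. Moreover, the new integral of $\dist(\cdot,K_{r,s})$ over $Q_\rho$ is at most $15/16$ of the old one plus $\delta|Q_\rho|$. By the Vitali covering theorem, we can make this modification in finitely many disjoint cubes so that the result $V_{k+1}$ satisfies
\[
\int_O\dist(V_{k+1},K_{r,s})\le\frac{15}{16}\int_O\dist(V_k,K_{r,s})+2^{-k}.
\]

The increment $V_{k+1}-V_k$ solves \eqref{linear} and is bounded. It has zero mean on each of the cubes, as does every compactly supported solution of \eqref{linear}. By taking the cubes small, we can make it as small as we wish in the weak topology of $L^2$. In particular we may require $|\langle V_{k+1}-V_k,V_i\rangle|\le2^{-k}$ for $i\le k$. Then
\[
\big|\norm{V_m-V_k}^2_{L^2}-\norm{V_m}^2_{L^2}+\norm{V_k}^2_{L^2}\big|\le2^{2-k}\qquad\text{for }m>k.
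\]
Hence the bounded sequence $\norm{V_k}_{L^2}$ converges, and $V_k$ converges in $L^2$ to a map $V$ with values in $K_{r,s}$. In the same way we can make the integrals $\int_Oz_0^\pm\cdot(z^\pm-z_0^\pm)$ as small as we wish. The estimate now follows from $|z^+|=r$ and $|z^-|=s$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}(a)}
From here to the end of the section, constants may depend on $M$. We omit the index $j$ and write $o(1)$ for quantities that tend to zero as $j\to\infty$.

The form $\omega=(B,B\times u-F)$ is closed and bounded, $|\nabla\omega|\le C\Lambda$, and $\omega\wedge\omega=-2B\cdot F$. Applying Theorem \ref{thm:forms} to a fixed multiple of $\omega$, we get a closed, simple, regular form $(\tilde B,\tilde E)$ which is bounded by $C$ and has $L^1$ distance $o(1)$ from $\omega$. Set
\[
V_0=(u,\ u\otimes u-B\otimes B-R,\ \tilde B,\ \tilde E).
\]
This map solves \eqref{linear} up to the term $\nabla\Pi$. It takes values in a fixed bounded subset of $\M$, and thus in $\U_{a,a}$ for a fixed $a$. It is smooth on an open set of full measure, and $\norm{G(V_0)}_{L^1}=o(1)$.

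Let $A$ be a bound for $|z_0^\pm|+3$, and fix $\kappa\in\,]0,1[$. Put $\tau=1-\kappa/A$, and let $\delta$ be the minimum of $\delta(r,s,\tau)$ over the finitely many pairs of multiples $r,s\in\,]0,A]$ of $\kappa$. By the Vitali covering theorem, almost all of $\D$ is covered by disjoint cubes on which $V_0$ is smooth and one of the following holds:
\begin{enumerate}[\upshape(1)]
\item $G(V_0)<\delta$, and for one such pair $\kappa<r-|z_0^+|<3\kappa$ and $\kappa<s-|z_0^-|<3\kappa$;
\item $G(V_0)>\delta/2$.
\end{enumerate}
In case (1), $V_0$ takes values in $\U_{r,s}$ by Proposition \ref{prop:FLS}(i). In case (2) we set $r=s=a$. The cubes of the second kind have total volume at most $2\norm{G(V_0)}_{L^1}/\delta$.

Apply Proposition \ref{prop:exact} in every cube. The velocity and the magnetic field of the resulting map form a weak solution $(v,b)$ of ideal MHD. It is bounded independently of $j$ and $\kappa$, and
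\[
\norm{v-u}_{L^2}^2+\|b-\tilde B\|_{L^2}^2\le C\kappa+C\delta^{-1}\norm{G(V_0)}_{L^1}.
\]
Letting $\kappa=\kappa_j$ tend to zero slowly, we obtain \eqref{close} for $p=1$. The uniform bounds then give it for all $p<\infty$. \qed

\begin{rem}
Each correction of the two-form is a sum of closed forms supported in cubes, and these have zero mean. Hence $b_j$ has zero spatial mean if $B_j$ does. In that case $(v_j,b_j)$ conserves magnetic helicity by \cite{KL}.
\end{rem}

\subsection{The proof of Theorem \ref{thm:limit}}
Let $M$ be the uniform bound, and write $\ell=\max\{\nu,\eta\}$ and $\mu=\min\{\nu,\eta\}$. We may assume that $\gamma\le1$. The energy inequality gives $\nu\norm{\nabla u}_{L^2}^2+\eta\norm{\nabla B}_{L^2}^2\le C$. The fluxes
\[
S=u\otimes u-B\otimes B-\nu(\nabla u+\nabla u^T),\qquad E=B\times u+\eta\nabla\times B
\]
are therefore bounded in $L^2(\D)$. Testing the momentum equation on $[t,t+h]$ with $u(t+h)-u(t)$, we get
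\[
\int_0^{1-h}\norm{u(t+h)-u(t)}_{L^2}^2\,dt\le2h\norm S_{L^2}\norm{\nabla u}_{L^2}\le Ch\mu^{-1/2}.
\]
The same estimate holds for $B$. Spatial translations by $y$ change $u$ and $B$ by at most $C|y|\mu^{-1/2}$ in $L^2$. Since $\ell\mu^{-1/2}\le\ell^{\gamma-1/2}$, all space-time translations of length at most $\ell$ change $(u,B)$ by at most $C\ell^\beta$ in $L^2$, where $\beta=(2\gamma-1)/4>0$.

Reflect $u$ and $B$ evenly, and $S$, $E$ and $\Pi$ oddly, across $t=0$ and $t=1$. The conservation laws remain valid. Mollifying them in space-time at scale $\ell$, we obtain an approximate solution $(u_\ell,B_\ell,\Pi_\ell,R,F)$ with
\[
R=u_\ell\otimes u_\ell-B_\ell\otimes B_\ell-S_\ell,\qquad F=B_\ell\times u_\ell-E_\ell.
\]
As $\nu,\eta\le\ell$, we have $|R|+|F|\le C$ and $\Lambda\le C/\ell$.

We estimate $\eps$. The dissipative terms contribute at most $C\ell^{1/2}$, and the times within $\ell$ of $0$ or $1$ contribute at most $C\ell$. The commutators of mollification and multiplication contribute at most $C\ell^\beta$, by the translation estimate. Thus $\eps\le C\ell^\beta$ and $\eps^{1/10}\log\Lambda\to0$. Since also $(u_\ell-u,B_\ell-B)\to0$ in $L^2$, the result follows from Theorem \ref{thm:main}(a). \qed

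\section{The proof of Theorem \ref{thm:main}(b)}

The example is a shear flow that evolves slowly in time and oscillates on many widely separated scales. At each scale, a simple form has to differ from it by a fixed proportion of the oscillation. These differences are orthogonal, and so they add up.

\subsection{A lacunary two-form}
We identify $\D$ with $]0,1[^4$ and write $\norm\cdot$ for the $L^2$ norm. Let $m$ be a large integer, $N=m^{12}$, and $\xi_\pm=dx_1\pm m^{-1}dx_4$. Define the 1-periodic forms
\[
\alpha_0=\sum_\pm\sum_{j=2}^4\frac{\sin(2\pi jm^2\xi_\pm\cdot z)}{2\pi jm^2}\,dx_j,\qquad
\beta_0=d\alpha_0=\sum_\pm\sum_{j=2}^4\cos(2\pi jm^2\xi_\pm\cdot z)\,\xi_\pm\wedge dx_j.
\]
Rescaling the coefficients, we set
\[
\alpha=m^{-2}\sum_{k=0}^{m^4-1}N^{-k}\alpha_0(N^kz),\qquad\text{so that}\qquad d\alpha=m^{-2}\sum_{k=0}^{m^4-1}\beta_0(N^kz).
\]
By orthogonality, $\norm{d\alpha}\le C$. Let $\omega_0=dx_1\wedge dx_2$.

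\begin{prop}\label{prop:far}
There is $c_0>0$ such that for $0<\theta\le c_0$ and $m\ge m_0(\theta)$, every closed simple form $\tilde\omega\in L^2(\D)$ satisfies $\norm{\tilde\omega-\omega_0-\theta\,d\alpha}\ge c_0\theta$.
\end{prop}

Let $\E_k$ denote averaging over the cubes of the grid of side $N^{-k}$. Put $\Delta_k=\E_{k+1}-\E_k$ and $A=\theta m^{-2}$. We first treat a single scale.

\begin{lem}\label{lem:onescale}
There is $c_1\in\,]0,1[$ such that the following holds for $0<\theta\le1$ and $m\ge m_0(\theta)$. If $\tilde\omega$ is closed and simple in $]0,1[^4$ and $\norm{\tilde\omega-\omega_0}\le1/2$, then $\norm{\Delta_0\tilde\omega-A\beta_0}\ge c_1A$.
\end{lem}

\begin{proof}
Let $\bar\omega=\E_0\tilde\omega$ and $\beta=\tilde\omega-\bar\omega$. Then $\norm\beta\le1/2$ and $|\bar\omega-\omega_0|\le1/2$. Seeking a contradiction, suppose that $\norm{\E_1\beta-A\beta_0}<c_1A$.

We begin by selecting one of the six waves. Since $|(\xi_+-\xi_-)\wedge\bar\omega|\ge1/m$, one of the two covectors, which we call $\xi$, satisfies
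\[
\mu:=|\xi\wedge\bar\omega|\ge\frac1{2m}.
\]
We have $\sum_{j=1}^4|dx_j\wedge\xi\wedge\bar\omega|^2=\mu^2$. The term $j=1$ is $m^{-2}$ times the term $j=4$, because $\xi\wedge\xi=0$. Hence $|\bar\omega\wedge\xi\wedge dx_j|\ge\mu/2$ for some $j\in\{2,3,4\}$.

Fix $\chi\in C_c^\infty(]0,1[^4)$ with $\int\chi=1$. Write $\vartheta=2\pi jm^2\xi\cdot z$ and $\varphi=\chi\cos\vartheta$. As $\tilde\omega$ is simple,
\begin{equation}\label{three}
0=\int\varphi\,\bar\omega\wedge\bar\omega+2\int\varphi\,\bar\omega\wedge\beta+\int\varphi\,\beta\wedge\beta.
\end{equation}
The first term is $O(m^{-10})$, by the decay of the Fourier transform of $\chi$.

For the second term, decompose $\bar\omega=\xi\wedge b+\bar\omega'$ with $|b|\le C$ and $|\bar\omega'|\le\mu$. Set
\[
\Theta=\varphi\,\bar\omega-d\Big(\frac{\chi\sin\vartheta}{2\pi jm^2}\,b\Big)=\varphi\,\bar\omega'-\frac{\sin\vartheta}{2\pi jm^2}\,d\chi\wedge b.
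\]
Then $|\Theta|\le C\mu$ and $|\nabla\Theta|\le Cm^2$. Since $\beta$ is closed,
\[
\int\varphi\,\bar\omega\wedge\beta=\int\Theta\wedge\beta=\int\Theta\wedge\E_1\beta+O(m^2/N).
\]
The form $\beta_0$ is closed as well, and its frequencies are at mutual distance at least $m$. Therefore
\[
\int\Theta\wedge\beta_0=\int\varphi\,\bar\omega\wedge\beta_0=\tfrac12\,\bar\omega\wedge\xi\wedge dx_j+O(m^{-10}).
\]
If $c_1$ is a sufficiently small absolute constant, it follows that
\begin{equation}\label{lower}
\Big|\int\varphi\,\bar\omega\wedge\beta\Big|\ge\Big(\frac14-Cc_1\Big)A\mu-Cm^{-10}\ge\frac{\theta}{16m^3}-Cm^{-10}.
\end{equation}

For the third term, let $\beta_\rho$ be the mollification of $\beta$ at scale $\rho=m^{-6}$. Near the support of $\chi$, the homotopy formula gives $\beta-\beta_\rho=d\zeta$ with $\norm\zeta\le C\rho$. Integrating by parts,
\[
\Big|\int\varphi\,(\beta\wedge\beta-\beta_\rho\wedge\beta_\rho)\Big|=\Big|\int d\varphi\wedge\zeta\wedge(\beta+\beta_\rho)\Big|\le Cm^2\rho.
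\]
On the same set $\norm{\beta_\rho}\le\norm{\E_1\beta}+C/(N\rho)\le Cm^{-2}$. The third term is thus $O(m^{-4})$. For large $m$ this contradicts \eqref{three} and \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:far}]
Let $\gamma=\tilde\omega-\omega_0-\theta\,d\alpha$. We may assume that $\norm\gamma\le\theta$, so that $\norm{\tilde\omega-\omega_0}\le C\theta\le1/4$.

Fix $k<m^4$. By Chebyshev's inequality, the mean of $|\tilde\omega-\omega_0|^2$ is at most $1/4$ on at least three quarters of the cubes of side $N^{-k}$. Applying Lemma \ref{lem:onescale} in these cubes after rescaling, we get
\[
\norm{\Delta_k\tilde\omega-A\beta_0(N^k\cdot)}\ge\tfrac34c_1A.
\]
On the other hand, $\Delta_k$ annihilates $\beta_0(N^i\cdot)$ for $i>k$. It maps this form to $O(m^2N^{i-k})$ for $i<k$, and it changes it by $O(m^2/N)$ for $i=k$. Hence
\[
\norm{\Delta_k(\theta\,d\alpha)-A\beta_0(N^k\cdot)}\le CAm^{-10},
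\]
and so $\norm{\Delta_k\gamma}\ge c_1A/2$ for large $m$. The $\Delta_k$ are mutually orthogonal projections. Summing over $k$ gives $\norm\gamma^2\ge m^4c_1^2A^2/4=c_1^2\theta^2/4$.
\end{proof}

\subsection{Completion of the proof}
We have $\alpha=\sum_{j=2}^4\Phi_j(x_1,t/m)\,dx_j$, where
\[
\Phi_j(y_1,y_2)=m^{-2}\sum_{k=0}^{m^4-1}\sum_\pm\frac{\sin\big(2\pi jm^2N^k(y_1\pm y_2)\big)}{2\pi jm^2N^k}.
\]
These functions are $m^{-2}$-periodic in each variable, and we use the normalised measure on the corresponding torus. Zygmund's inequality for lacunary series \cite[V.8]{Zyg} gives $\norm{\nabla\Phi_j}_{L^4}\le C$.

Let $\kappa\ge1$. By Lipschitz truncation \cite{AF}, $\Phi_j$ agrees with a periodic $C\kappa$-Lipschitz function outside a set of measure $C\kappa^{-4}$. Mollifying that function at scale $N^{-m^4}$, we obtain a smooth $\Psi_j$ with
\[
|\nabla\Psi_j|\le C\kappa,\qquad|\nabla^2\Psi_j|\le C\kappa N^{m^4},\qquad\norm{\nabla\Psi_j-\nabla\Phi_j}\le C/\kappa+C/m.
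\]
Set $\psi_j(x,t)=\theta\,\Psi_j(x_1,t/m)$, $\Pi=0$ and
\begin{align*}
u&=(0,-\partial_1\psi_4,0),& R&=-\partial_t\psi_4\,(e_1\otimes e_2+e_2\otimes e_1),\\
B&=(0,-\partial_1\psi_3,1+\partial_1\psi_2),& F&=(0,\partial_t\psi_2,\partial_t\psi_3).
\end{align*}
The fields $u$ and $B$ are orthogonal to $e_1$ and depend only on $(x_1,t)$. They are thus divergence free, and $\nabla\cdot(u\otimes u-B\otimes B)=0$. The field
\[
B\times u=\big((1+\partial_1\psi_2)\,\partial_1\psi_4,\,0,\,0\big)
\]
is curl free. Since $\partial_tu=\nabla\cdot R$ and $\partial_tB=\nabla\times F$, we have an approximate solution.

The two-form $(B,B\times u)$ differs from $\omega_0+\theta\,d\alpha$ in $L^2$ by at most
\[
C\big(\theta/\kappa+\theta/m+\theta^2\kappa^2\big).
\]
We fix first $\kappa$ and then $\theta\le c_0$ so that this is at most $c_0\theta/2$ for all large $m$. The approximate solutions are then bounded uniformly in $m$, and
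\[
|R|+|F|\le C/m,\qquad\log\Lambda\le Cm^4\log m.
\]
In particular $\eps^5\log\Lambda\to0$ as $m\to\infty$.

Finally, let $(v,b)\in L^4(\D)$ be a weak solution of ideal MHD. Then $(b,b\times v)$ is a closed simple form in $L^2$. With $\delta=\norm{v-u}_{L^4}+\norm{b-B}_{L^4}$, Proposition \ref{prop:far} gives
\[
c_0\theta/2\le\norm{(b,b\times v)-(B,B\times u)}\le C(\delta+\delta^2).
\]
Thus $\delta$ is bounded below independently of $m$, as claimed. \qed

\begin{rem}
The forms $(B,B\times u-F)$ above are closed and uniformly bounded, and their wedge squares tend to zero uniformly. Yet they stay at a fixed $L^2$ distance from all closed simple forms. So the factor $\log\Lambda$ cannot be removed from Theorem \ref{thm:forms}, whatever power of $\eps$ is used.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Ration. Mech. Anal. 86 (1984).

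\bibitem{BBV} R. Beekie, T. Buckmaster and V. Vicol, \emph{Weak solutions of ideal MHD which do not conserve magnetic helicity}, Ann. PDE 6 (2020).

\bibitem{Bet} F. Bethuel, \emph{A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. 219 (2020).

\bibitem{CKPS} A. Chern, F. Kn\"oppel, U. Pinkall and P. Schr\"oder, \emph{Inside fluids: Clebsch maps for visualization and processing}, ACM Trans. Graph. 36 (2017).

\bibitem{CFKW} E. Chiodaroli, E. Feireisl, O. Kreml and E. Wiedemann, \emph{$\mathcal A$-free rigidity and applications to the compressible Euler system}, Ann. Mat. Pura Appl. 196 (2017).

\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).

\bibitem{DM} R. DiPerna and A. Majda, \emph{Oscillations and concentrations in weak solutions of the incompressible fluid equations}, Comm. Math. Phys. 108 (1987).

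\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas, \emph{H\"older continuous dissipative solutions of ideal MHD with nonzero helicity}, preprint (2025).

\bibitem{FL} D. Faraco and S. Lindberg, \emph{Proof of Taylor's conjecture on magnetic helicity conservation}, Comm. Math. Phys. 373 (2020).

\bibitem{FLS21} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi, Jr., \emph{Bounded solutions of ideal MHD with compact support in space-time}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{FLS24} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi, Jr., \emph{Magnetic helicity, weak solutions and relaxation of ideal MHD}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{GW} D. Gallenm\"uller and E. Wiedemann, \emph{Which measure-valued solutions of the monoatomic gas equations are generated by weak solutions?}, arXiv:2109.09513.

\bibitem{GS} M. Giardi and L. Sz\'ekelyhidi, Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.

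\bibitem{HR} R. Hardt and T. Rivi\`ere, \emph{Connecting topological Hopf singularities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 2 (2003).

\bibitem{KL} E. Kang and J. Lee, \emph{Remarks on the magnetic helicity and energy conservation for ideal magneto-hydrodynamics}, Nonlinearity 20 (2007).

\bibitem{KM} E. A. Kuznetsov and A. V. Mikhailov, \emph{On the topological meaning of canonical Clebsch variables}, Phys. Lett. A 77 (1980).

\bibitem{Man} F. Manin, \emph{Plato's cave and differential forms}, Geom. Topol. 23 (2019).

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. 1 (1999).

\bibitem{Sch} S. Schiffer, \emph{$L^\infty$-truncation of closed differential forms}, arXiv:2102.07568.

\bibitem{SW} L. Sz\'ekelyhidi, Jr. and E. Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. 206 (2012).

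\bibitem{Tar} L. Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV, Pitman, 1979.

\bibitem{Zyg} A. Zygmund, \emph{Trigonometric Series}, Vol. I, Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
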